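\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ch}{ch}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
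\newcommand{\Mr}{\mathcal{M}^{\rm reg}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pH}{{}^{\mathfrak p}\!H}
\newcommand{\Fc}{F_{\rm can}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}

\title{Real Higgs bundles and their mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
It has been known since Riemann that a curve of genus $p$ has $2^{p-1}(2^p+1)$ even theta characteristics and $2^{p-1}(2^p-1)$ odd ones. These are the dimensions of the symmetric and exterior squares of a vector space of dimension $2^p$, the space of second order theta functions. In this article the curve is a spectral curve, and we shall see that these spaces fit together to give a solution of the Yang-Mills equations on the moduli space of Higgs bundles.

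The question comes from Hitchin's paper \cite{Hit}. Let $\M$ be the hyperk\"ahler moduli space of stable Higgs bundles of rank $n$ and degree zero on a compact Riemann surface. A smooth fibre of its integrable system is the Jacobian of a spectral curve $S$, whose genus we call $p$. Hitchin showed that the flat real bundles in this fibre correspond to theta characteristics on $S$, and that the parity determines the Stiefel-Whitney class $w_2$. A real character variety is a BAA-brane, so according to \cite{KW} its mirror should be a bundle with a hyperholomorphic connection. For $U(m,m)$ he found a candidate in the exterior powers of the null-space of a Dirac operator. For $SL(n,\R)$ and $Sp(2m,\R)$, the main subjects of his paper, he left the problem open.

The proposal for $U(m,m)$ has since been tested in \cite{HMP} and generalized in \cite{HLM}, following \cite{BZSV}, and there is a conjecture for the support of the mirror of any real form \cite{BS}. But the generalization excludes symmetric spaces with roots of type N, and $GL(n)/O(n)$ is the basic example of these. There is also an older prediction of the same nature. Gukov \cite{Guk} argued that the canonical coisotropic brane at level $k$, which is the $k$th power of the determinant line bundle, should have a hyperholomorphic mirror of higher rank. As far as we know, neither bundle has been constructed for general $n$.

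One construction serves for both. For all $n$ and $k$ we produce a hyperholomorphic $PU(k^p)$-connection, for the true hyperk\"ahler metric, whose projective bundle restricts on each smooth fibre to that of the Fourier-Mukai transform of the $k$th power of the theta bundle (Theorem \ref{main}). It is smooth outside a subset $Z\subset\M$ of real codimension at least four, and so it extends across the divisor of singular fibres at its general points. This is where the difficulty lies, since over the smooth fibres alone there is an obvious flat solution. Now take $k=2$ and $n\ge 3$, and let $\bW$ be the locally defined vector bundle of rank $2^p$. Then $\bW\otimes\bW$ can be defined globally and is the mirror of the $GL(n,\R)$-character variety, equipped with a line bundle of finite order on its regular part. It splits according to the Stiefel-Whitney classes. For $SL(n,\R)$ the mirror of $w_2=0$ is a summand of $\Sym^2\bW$ and that of $w_2=1$ is a summand of $\Lambda^2\bW$ (Theorem \ref{real}).

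The fibre of $\bW$ at a local system $E$ arises as a multiplicity space. We adapt Laumon's sheaf \cite{Lau1} and the averaging functor of \cite{FGV} to sheaves twisted by a $k$th root of the determinant line bundle. This is the metaplectic setting, studied by Lysenko for tori and in rank two \cite{Lys1},\cite{Lys2}. The result is a local system on an open set of the moduli space of bundles. Following the idea of Donagi and Pantev \cite{DP} we study it through its Higgs field, and find that it consists of $k^p$ copies of one irreducible local system. Its endomorphisms act on harmonic forms, and this provides the connection. The suggestion that the orthogonal group should be related to a metaplectic double cover comes from Jacquet's conjecture on periods of automorphic forms \cite{Jac}.

We do not know whether $Z$ is empty, and the case of $Sp(2m,\R)$ is not treated here.

\section{Higgs bundles}\label{higgs}
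We recall what is needed from \cite{Hit1},\cite{Sim},\cite{BNR}. Let $\Sigma$ be a compact Riemann surface of genus $g>1$ with canonical bundle $K$ and an even theta characteristic $K^{1/2}$, and fix integers $n,k\ge 2$. A point $(E,\Phi)$ of $\M$ carries a unitary connection $A$ with $F_A+[\Phi,\Phi^*]=0$. For $\lambda\in\C$ put
$$D_\lambda=\bar\partial_A+\Phi+\lambda(\partial_A+\Phi^*).$$
This has square zero and depends holomorphically on $(A,\Phi)$ for one of the complex structures $I_\lambda$ of the hyperk\"ahler family. Here $I_0=I$ and $I_{\pm1}=\pm J$, and $I_i$ anticommutes with both. For $\lambda\ne0$, after rescaling forms according to type, $D_\lambda$ is the flat connection $\nabla_A+\lambda^{-1}\Phi+\lambda\Phi^*$. We also write $E$ for the irreducible local system at $\lambda=1$. A unitary connection on a bundle over an open set of $\M$ is {\it hyperholomorphic} if its curvature has type $(1,1)$ for every $I_\lambda$.

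The characteristic polynomial gives a map $h:\M\to B=\bigoplus_{1\le i\le n}H^0(\Sigma,K^i)$ and a spectral curve $\pi:S\to\Sigma$ in the total space of $K$. Let $\Mr$ be the open set where $S$ is smooth. Then $K_S\cong\pi^*K^n$, the genus is $p=n^2(g-1)+1$, and the fibre of $h$ consists of the Higgs bundles
$$E_\eta=\pi_*(\eta\otimes\pi^*K^{(n-1)/2}),\qquad \eta\in\Jac(S).$$
The canonical section is $\eta=0$. By self-duality each $a\in\Jac(S)$ defines a degree zero line bundle $P_a$ on $\Jac(S)$, trivialized at the origin.

The points of order dividing $k$ form a multisection $\M[k]\subset\Mr$. The Fourier-Mukai transform of a line bundle $\mathcal T$ on $\M[k]$ is a vector bundle on $\Mr$ whose restriction to a fibre is $\bigoplus\mathcal T_a\otimes P_a$, summed over $a\in\Jac(S)[k]$. Conversely, by Grauert's theorem, any holomorphic bundle on $\Mr$ with these restrictions is such a transform, $\mathcal T_a$ being the space of homomorphisms from $P_a$. If $\mathcal T$ is trivial the transform has a flat unitary connection. Its monodromy around the discriminant permutes the summands, however, so this connection does not extend.

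Let $\Theta$ be the class of the theta divisor, $G$ a line bundle with $c_1(G)=k\Theta$, and $t_a$ translation by $a$. The Fourier-Mukai transform of $G$ is the bundle $W_S$ of rank $k^p$ whose fibre at $\eta$ is $H^0(G P_\eta)$. The theta group acts irreducibly on this space \cite{Mum}, so
\begin{equation}
\End H^0(GP_\eta)=\bigoplus_{a\in\Jac(S)[k]}\Hom(t_a^*(GP_\eta),GP_\eta).
\label{theta}
\end{equation}
As $\eta$ varies this gives $\End W_S\cong\bigoplus P_a$, a graded algebra in which the summands commute up to the Weil pairing. Up to isomorphism it is independent of the choice of $G$.

\section{Spectral data for perverse sheaves}
The local systems we meet will have singularities, so we need spectral data for any semisimple perverse sheaf $F$ on a smooth quasi-projective variety $X$. Extend $F$ as an intersection complex to a smooth compactification. By Mochizuki's theorem \cite{Mo1}, it underlies a polarizable, purely imaginary, pure twistor $D$-module in the sense of Sabbah \cite{Sab}, and this correspondence is fully faithful. Part of the structure is a left module $M$, without $\lambda$-torsion, over the ring generated by functions on $X\times\C$ and the operators $\lambda\,\partial/\partial x_i$. At $\lambda=1$ it is the $D$-module of $F$. At $\lambda=0$ we obtain a coherent sheaf on $T^*X$,
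$$\spe F=M/\lambda M.$$
We use the following properties of this $\C$-linear functor. Perverse cohomology is denoted by $\pH^j$.

\begin{itemize}
\item[(S1)] If $F\ne0$ then $\spe F$ is non-zero and Cohen-Macaulay of pure dimension $\dim X$. (The dual of $M$ lies in a single degree and has no $\lambda$-torsion \cite[Ch.~13]{Mo2}, so the dual of $M/\lambda M$ lies in a single degree.) Where $F$ is a local system, $M$ comes from a harmonic metric and $\spe F$ is the corresponding Higgs bundle. Endomorphisms of $F$ preserve both its unitary connection and its Higgs field.

\item[(S2)] The functor commutes with exterior products, with smooth pull-back, and with tensoring by a harmonic bundle pulled back from a smooth projective variety \cite{Sab},\cite[Ch.~11]{Mo2}.

\item[(S3)] If $q:Q\to Y$ is projective then $\pH^jq_*F$ is semisimple, and its twistor $D$-module is the direct image \cite{Sab},\cite{Mo1}. Since this has no $\lambda$-torsion,
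$$\spe(\pH^jq_*F)=R^j\rho_*(L\varpi^*\spe F\otimes\omega_{Q/Y}),$$
where $\varpi$ and $\rho$ are the maps from $Q\times_YT^*Y$ to $T^*Q$ and $T^*Y$. If $q$ is smooth and $F$ is a local system, the direct image is the harmonic bundle of fibrewise harmonic forms.

\item[(S4)] If $F$ is of geometric origin then $\spe F$ is the graded module of its Hodge filtration \cite{Sai}. Its support, with multiplicities, is therefore the characteristic cycle of $F$.
\end{itemize}
By (S2) we may also speak of $\spe F$ when $X$ is a smooth stack. It is a sheaf on the cotangent stack, and statements about it can be checked in smooth charts.

We need one more fact, which is the transport equation of semiclassical analysis (compare \cite{BGKP}). The square root in the statement need only exist locally.

\begin{prp}\label{half}
Suppose that on some open subset of $T^*X$ the sheaf $\spe F$ is a vector bundle on a smooth subvariety $\Xi$. Then $\Xi$ is Lagrangian and $\spe F\otimes(K_XK_\Xi^{-1})^{1/2}$ has a natural holomorphic connection, compatible with smooth pull-back.
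\end{prp}
\begin{prf}
Replace $M$ by $M\otimes K_X^{1/2}$. An operator on half-forms has a Weyl symbol which is independent of coordinates modulo $\lambda^2$. So a function $f$ on $T^*X$ defines an operator $\hat f$ modulo $\lambda^2$, and $\hat u\hat f$ has symbol $uf+\lambda\{u,f\}/2$. If $f$ annihilates $M/\lambda M$ then $\partial_f=\lambda^{-1}\hat f$ acts on $M/\lambda M$, and
$$\partial_f(us)=u\partial_fs+\{f,u\}s,\qquad \partial_{uf}s=u\partial_fs+\tfrac12\{f,u\}s.$$
Taking $u$ in the annihilator, the first identity shows that $\Xi$ is coisotropic, hence Lagrangian by (S1). The Hamiltonian vector fields $\{f,\cdot\}$ therefore span its tangent bundle. The Lie derivative along these fields on $K_\Xi^{1/2}$ satisfies the same two identities. On the tensor product with $K_\Xi^{-1/2}$ the terms $\frac12\{f,u\}$ cancel and we have a connection.
\end{prf}

\section{The canonical section}
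Let $\Bun_\chi$ be the stack of rank $n$ bundles $V$ on $\Sigma$ with Euler characteristic $\chi$. It is smooth of dimension $p-1$ and its cotangent vectors are Higgs fields. Let $\mathcal B_\chi$ be the stack of pairs $(V,\ell)$, where $\ell$ is a line with an isomorphism $\ell^k\cong\det R\Gamma(\Sigma,V)$. The group $\mu_k$ of $k$th roots of unity acts on $\ell$, and a sheaf on $\mathcal B_\chi$ is called {\it twisted} if $\mu_k$ acts on it by the same character. For a twisted semisimple perverse sheaf $F$ we then have $\spe F=\ell\otimes\bar F$ with $\bar F$ a sheaf on $T^*\Bun_\chi$.

Fix a smooth spectral curve $S$. Let $\J\subset T^*\Bun_\chi$ be the corresponding fibre, the stack of line bundles on $S$ with Euler characteristic $\chi$. Two kinds of sheaf will occur. We say that $F$ has {\it rank $r$ on $S$} if $\bar F$ is a vector bundle of rank $r$ on $\J$. We say that $F$ is {\it transverse of degree $s$} if, in a neighbourhood of $\J$, $\bar F$ is a line bundle on a smooth substack which meets $\J$ in $s$ reduced points.

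The effect of the twist is to constrain the rank.

\begin{prp}\label{divide}
If $F$ has rank $r$ on $S$, then on the Jacobian $\ch\bar F=r\exp(\Theta/k+\kappa)$, where $\kappa$ is the Chern class of a line bundle. In particular $k^p$ divides $r$.
\end{prp}
\begin{prf}
In a chart $Y$ the support is $\Xi=Y\times_{\Bun}\J$. As $K_\J$ is trivial, $K_YK_\Xi^{-1}$ is the pull-back of $K_{\Bun}$. By Proposition \ref{half} the bundle
$$\bar F^{\otimes 2k}\otimes(\det R\Gamma)^2\otimes K_{\Bun}^k$$
has a holomorphic connection on $\J$. Pull it back to the Jacobian by a normalized Poincar\'e bundle, so that $c_1(\det R\Gamma)=-\Theta$. A bundle with a holomorphic connection on a compact K\"ahler manifold has vanishing rational Chern classes \cite{At1}, which gives the formula with $\kappa=-c_1(K_{\Bun})/2$.

By Grothendieck-Riemann-Roch, $c_1(K_{\Bun})$ is the integral over $\Sigma$ of the class $(n-1)c_1^2-2nc_2$ of the universal bundle. The K\"unneth decomposition shows that the integral of $c_1^2$ is even, so $\kappa$ is integral. Twisting $\bar F$ by a line bundle of class $-\kappa$ gives a bundle of Euler characteristic $r\,\Theta^p/(p!\,k^p)=r/k^p$, and this must be an integer.
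\end{prf}

Our first transverse sheaf comes from the canonical section, tensored with $K^{1/2}$ to make $\chi=0$.

\begin{prp}\label{can}
There is a twisted perverse sheaf $\Fc$ on $\mathcal B_0$ which is transverse of degree $1$ for every smooth $S$. It is the intersection complex of a rank one local system of finite order, and all bundles in its support have the same determinant.
\end{prp}
\begin{prf}
Put $K_i=K^{n/2-i}$ for $0\le i<n$ and $V_0=\bigoplus K_i=\pi_*\pi^*K_0$. The bundles whose Harder-Narasimhan quotients are $K_0,\dots,K_{n-1}$ form a smooth locally closed substack. The classes in $\Ext^1(K_i,K_{i-1})=H^1(\Sigma,K)=\C$ give a smooth map from it, with connected fibres, to the quotient stack $\C^{n-1}/(\C^*)^n$, where the torus acts by the simple roots $\alpha_i$. Since $H^1(\Sigma,K^j)=0$ for $j>1$, the only bundle over the origin is $V_0$.

The line bundle $\det R\Gamma$ is given by a character of the torus. This is trivial on scalars because $\chi=0$, so it has the form $\prod\alpha_i^{c_i}$. A twisted sheaf on the quotient is therefore obtained as an exterior product of sheaves on the $n-1$ lines, as follows. If $k$ divides $c_i$ take the skyscraper sheaf at the origin. Otherwise take the intersection complex of the rank one local system on $\C^*$ with the required monodromy, which is a non-trivial $k$th root of unity. In both cases the cotangent fibre at the origin has multiplicity one in the characteristic cycle. Pull back the product and let $\Fc$ be its extension as an intersection complex. The conormal space of $V_0$ has multiplicity one in its characteristic cycle.

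Suppose $L$ is a line bundle on a smooth spectral curve and $\pi_*L$ is in the support of $\Fc$. By semicontinuity $\Hom(\pi^*K_0,L)=\Hom(K_0,\pi_*L)\ne0$. The degrees agree, so $L\cong\pi^*K_0$ and $\pi_*L\cong V_0$. Thus near $\J$ the support of $\spe\Fc$ is just the conormal space of $V_0$, which is smooth. By (S1) and (S4), $\spe\Fc$ is a line bundle on it. Finally, for any family of Higgs fields on $V_0$ with spectral curve $S$, the inclusion $K_0\subset V_0$ gives an isomorphism $\pi^*K_0\cong L$ of families. So the intersection with $\J$ is one reduced point.
\end{prf}

The second comes from a cotangent fibre. A general bundle $V$ has no non-zero nilpotent Higgs field \cite{Lau2}, so the characteristic polynomial is a finite map from $H^0(\Sigma,\End V\otimes K)$ onto $B$, of degree
$$m=\prod_{i=1}^n i^{\,\dim H^0(\Sigma,K^i)}.$$
Thus $\J\to\Bun_\chi$ is generically \'etale of degree $m$, whatever $S$ and $\chi$ may be. A stable bundle $V$ with $\chi=0$ defines a locally closed substack of $\mathcal B_0$ of codimension $p$, with automorphism group $\C^*\times\mu_k$. It carries a twisted local system of rank one, which we place in perverse degree zero. Let $\delta_V$ be the extension by zero and $IC_V$ the intersection complex.

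\begin{prp}\label{delta}
Given $S$, for general $V$ the sheaf $IC_V$ is transverse of degree $m$. For every other simple constituent $F$ of the perverse cohomology of $\delta_V$, the support of $\spe F$ does not meet $\J$.
\end{prp}
\begin{prf}
The other constituents are supported away from $V$. So by (S4) it is enough to show that if $(V',\Phi')\in\J$ lies in the characteristic variety of $\delta_V$, then $V'\cong V$.

The bundles $V$ and $V'$ in question lie in bounded families. Choose a reduced divisor $D=x_1+\dots+x_s$ such that $\Hom(V,V'(-D))=0$ for all of them. Let $Y$ and $Y'$ be smooth charts, for $V$ and $V'$ respectively, of the stack of points of $\mathcal B_0$ with a trivialization on $D$. The cotangent vectors of this stack are Higgs fields with simple poles on $D$. Restriction to $D$ embeds the triples $(y,y',[f])$, where $f:V_y\to V'_{y'}$ is non-zero, as a closed subset of $Y\times Y'\times{\rm P}^{sn^2-1}$. The part where $\det f(x_1)\neq0$ is the smooth variety of isomorphisms up to scale. Comparison of $\ell$ and $\ell'$ defines a rank one local system on it. Let $\tilde\delta$ be its extension by zero, and $\delta$ the direct image on $Y\times Y'$. Up to a shift, $\delta$ restricts on $\{y\}\times Y'$ to $\delta_{V_y}$.

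Since $V$ and $V'$ can be deformed together keeping $f\vert_D$ fixed, the first two components of a conormal vector to the variety of isomorphisms are Higgs fields $(-\Phi,\Phi')$, with poles on $D$, such that
\begin{equation}
f\Phi=\Phi'f.
\label{inter}
\end{equation}
By \cite[Theorem 3.2]{Gin}, the characteristic variety of $\tilde\delta$ is the limit as $t\to0$ of the conormal bundle translated by $t\,d\log\det f(x_1)$, in each affine chart of the projective space. The translation changes only the third component, so (\ref{inter}) still holds in the limit, with $f\ne0$. The projection to $Y\times Y'$ is proper, so at each point of the characteristic variety of $\delta$ there is a non-zero $f$ satisfying (\ref{inter}). For general $y$ the restriction to $\{y\}\times Y'$ is non-characteristic, so the same is true for $\delta_{V_y}$ (see \cite{KS} for these estimates).

Now the image of $f$ is invariant under $\Phi'$ away from $D$. If the spectral curve is irreducible it must have rank $n$, and since the degrees are equal $f$ is an isomorphism.
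\end{prf}

\section{Torsion sheaves}
Let $\Coh_d$ be the stack of torsion sheaves $T$ of length $d$ on $\Sigma$. It is smooth of dimension zero, and is locally the quotient of $\mathfrak{gl}(d)$ by conjugation. A cotangent vector is a homomorphism $T\to T\otimes K$, so $T^*\Coh_d$ consists of sheaves of length $d$ on the total space of $K$, or locally of pairs of commuting matrices. Twisted sheaves are defined as before, using $k$th roots of $\det H^0(T)$.

Take $d=Nk$. Call a torsion sheaf {\it cyclic} if it is a line bundle on a subscheme. The cyclic sheaves form an open substack of $\Coh_d$ which is smooth over the symmetric product $\Sigma^{(d)}$, and $D\mapsto kD$ embeds $\Sigma^{(N)}$ in $\Sigma^{(d)}$. If $T$ is a line bundle on $kD$, filtering by powers of the ideal of $D$ gives
$$\det H^0(T)\cong\det H^0(T\vert_D)^k\otimes\Nm_D(\OO(-D))^{k(k-1)/2},$$
and duality on $D$ gives $\Nm_D(\OO(-D))\cong\Nm_D(K)\otimes\det H^0(\OO_D)^2$. So on this locus there is a canonical $k$th root
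$$\det H^0(T\vert_D)\otimes(\Nm_D(K^{1/2})\otimes\det H^0(\OO_D))^{k-1},$$
which is multiplicative for disjoint divisors. Comparing it with $\ell$ defines a twisted local system $\sigma$ of rank one and order $k$.

For $E\in\M$ let $E^{(N)}$ be the part of the direct image of $E^{\boxtimes N}$ on $\Sigma^{(N)}$ which is invariant under the symmetric group. We define $\LL_E$ to be the extension of $\sigma\otimes E^{(N)}$ as an intersection complex. For $k=1$ this is Laumon's sheaf.

From now until the end of Section \ref{hecke} we assume $E\in\Mr$, and $S$ is the spectral curve of $(E,\Phi/k)$, with equation $f=0$. We identify it with the spectral curve of $(E,\Phi)$ by scaling.

\begin{prp}\label{laumon}
Let $\Xi_E$ be the support of $\spe\LL_E$. Every sheaf in $\Xi_E$ is annihilated by $f^k$. A line bundle on a divisor of $S$ lies in $\Xi_E$ if and only if the divisor is $kD$ with $D\in S^{(N)}$. Near such a point, in coordinates $(u,v)$ in which $S$ is $v=0$ and $u$ separates the points of $D$, $\Xi_E$ is the smooth family of cyclic sheaves with ideals
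\begin{equation}
(\phi(u)^k,\;v-\phi(u)\psi(u)),
\label{ideal}
\end{equation}
where $\phi$ is monic of degree $N$ and $\deg\psi<N(k-1)$. There $\spe\LL_E$ is a line bundle on $\Xi_E$.
\end{prp}
\begin{prf}
\noindent 1. We show first that the sheaves in $\Xi_E$ are set-theoretically supported on $S$.

Suppose $N=1$ and write locally $\mathfrak{gl}(k)=\C\times\mathfrak{sl}(k)$, the coordinate on the first factor being the trace divided by $k$. Then $\LL_E$ is the exterior product of $E$ with the intersection complex of a local system on the regular nilpotent orbit, on which the centre of $SL(k)$ acts faithfully. The latter is Lusztig's cuspidal sheaf. Its Fourier transform also has nilpotent support \cite{Lus},\cite{Mir}, so its characteristic variety consists of pairs of nilpotent matrices. By (S2) the cotangent vectors in $\Xi_E$ are of the form $\xi/k$ plus a nilpotent, where $\xi$ is an eigenvalue of $\Phi$, as required.

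For general $N$ consider the stack of filtrations of $T$ with $N$ quotients of length $k$. It is smooth over $(\Coh_k)^N$ and projective over $\Coh_d$. Pull back the exterior product of the sheaves just considered and take the direct image. Where $D$ is reduced this is the direct image from the covering which orders the points, so by semisimplicity $\LL_E$ is a direct summand of its $\pH^0$. By (S2) and (S3), a sheaf in $\Xi_E$ has a filtration whose quotients lie in the support for $N=1$.

\noindent 2. The sheaves supported set-theoretically on $S$ are locally pairs of commuting matrices $(u,v)$ with $v$ nilpotent. These form the union of the conormal bundles of the nilpotent orbits, each irreducible of dimension $d^2$. By (S1), $\Xi_E$ is a union of the closures of some of them. For a general $u$ commuting with $v$, each generalized eigenspace is a single Jordan block of $v$. So a general point of a component of $\Xi_E$ is the structure sheaf of a union of curvilinear schemes transverse to $S$. We may also assume that they are transverse to the fibres of $K$, and lie over distinct points of $\Sigma$ which are not branch points. The underlying sheaf on $\Sigma$ is then cyclic.

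\noindent 3. On the cyclic locus $\LL_E$ is, apart from $\sigma$, pulled back from the sheaf $E^{(N)}$ on $\Sigma^{(N)}\subset\Sigma^{(d)}$. A cotangent vector to $\Sigma^{(d)}$ at $kD$ is a section $\xi$ of $K$ on $kD$, and its restriction to $\Sigma^{(N)}$ is $k\xi\vert_D$. So $\xi$ lies in $\Xi_E$ exactly when $k\xi\vert_D$ lies in the support of $\spe E^{(N)}$, and the multiplicities agree.

By (S3), $\spe E^{(N)}$ is computed locally from the Higgs bundle $E$. Away from the branch points this is a sum of trivial line bundles with Higgs fields $\theta_1,\dots,\theta_n$, and these one-forms have distinct values at each point. Suppose $D$ has multiplicity $b$ at $x$. At the cotangent vector $k\xi\vert_{bx}$ only the summand of $E^{\boxtimes b}$ with all $b$ indices equal to some $i$ can contribute. This summand is the pull-back of a rank one Higgs bundle on $\Sigma^{(b)}$, and the $b$th symmetric power of the constant sheaf is constant. By the projection formula, its contribution is a line bundle on the locus $k\xi\vert_{bx}=\theta_i\vert_{bx}$. In other words, the graph of $\xi$ over $bx$ lies in $S$. At a general point of a component the graph is transverse to $S$, and so $b=1$.

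\noindent 4. It follows that $\Xi_E$ is the closure of the irreducible family of unions of $N$ curvilinear schemes of length $k$ at distinct points of $S$, and that $\spe\LL_E$ has multiplicity one along it. The function $f^k$ vanishes on these schemes and their cycles are divisible by $k$, and both conditions are closed. Near a line bundle on a divisor of $S$, every sheaf is cyclic with ideal $(\alpha(u),v-\beta(u))$, where $\alpha$ is monic of degree $d$ and $\deg\beta<d$. Our family is dense in the locus where $\alpha=\phi^k$ and $\phi$ divides $\beta$. This is (\ref{ideal}), and it is smooth. A Cohen-Macaulay sheaf of multiplicity one with smooth support is a line bundle on its support.
\end{prf}

\section{Hecke transforms}\label{hecke}
Now fix
$$N=2p-1,\qquad e=N-p,\qquad d=Nk,$$
so that $S^{(N)}\to\Pic^N(S)$ is a projective bundle with fibres of dimension $e$. Consider the stack of inclusions $V\subset V'$ with $\chi(V)=0$ and quotient $T$ of length $d$, together with roots $\ell,\ell'$ for $V$ and $V'$. Then $\ell'\ell^{-1}$ is a root for $T$. Let $a,a',b$ be the maps which give $V,V',T$ with their roots. Both $(a,b)$ and $(a',b)$ are smooth of relative dimension $nd$, and apart from the choice of root $a$ and $a'$ are smooth and projective. Hence the functors on twisted sheaves
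$$\Av F=a'_*(a^*F\otimes b^*\LL_E)[nd],\qquad \Av'F=a_*(a'^*F\otimes b^*\LL_E^\vee)[nd]$$
are both left and right adjoint to each other. Here $\LL_E^\vee$ is the Verdier dual. It is given by the same construction applied to $E^*$ and $\sigma^{-1}$, so Proposition \ref{laumon} holds for it with $-\Xi_E$ in place of $\Xi_E$.

On the spectral curve these functors send $L$ to $L(\pm kD)$. More precisely:

\begin{prp}\label{av}
Let $F$ be a twisted semisimple perverse sheaf.

\noindent {\rm (i)} If the support of $\spe F$ does not meet $\J$, then $\Av F=0$.

\noindent {\rm (ii)} If $F$ is transverse of degree $s$, then $\Av F$ lies in perverse degrees $-e,\dots,e$ and $\pH^{\pm e}\Av F$ have rank $sk^{2p}$ on $S$. If $s=1$ and $L$ is the point of intersection, then
$$\spe\pH^{-e}\Av F\cong\ell\otimes[k]_*G,$$
where $G$ is a line bundle on $\Pic^N(S)$ and $[k]$ is the covering $\xi\mapsto L\xi^k$.

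\noindent {\rm (iii)} If $F$ has rank $r$ on $S$ and $\Av'F\ne0$, then the lowest non-zero perverse cohomology of $\Av'F$ is in degree $-N$ and has positive rank on $S$.
\end{prp}
\begin{prf}
Take a chart $Y$ of the target and let $q:Q\to Y$ be the smooth projective family of modifications. The tensor product in the definition descends to $Q$. By (S2) its spectral sheaf is pulled back from an exterior product. Let $\Xi\subset T^*Q$ be the support, and put $C=Q\times_YT^*Y$ and $\Gamma=\Xi\cap C$.

\noindent 1. We first determine $\Gamma$. For $\Av$, a point of $\Xi$ is given by a Higgs field on $V$ in the support of $\spe F$ and one on $T$ in $\Xi_E$. Its component along the fibre of $q$ lies in $\Hom(V,T)^*=\Ext^1(T,V\otimes K)$, and is the obstruction to finding a Higgs field $\Phi'$ on $V'$ which induces the two given ones. If $\Phi'$ exists it is unique. So $\Gamma$, as a scheme, parametrizes inclusions of Higgs bundles $(V,\Phi_V)\subset(V',\Phi')$ with $(V,\Phi_V)$ in the support of $\spe F$ and quotient in $\Xi_E$. For $\Av'$ the same holds, with $(V',\Phi')$ in the support of $\spe F$.

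Let $f'$ be the characteristic polynomial of $\Phi'$. If $f'\ne f$ then, since $f$ is irreducible, $f(\Phi')^k$ is injective with cokernel of length $kn^2(2g-2)=k(2p-2)$. By Proposition \ref{laumon}, $T$ is a quotient of this cokernel, which contradicts $N>2p-2$. So both Higgs bundles lie in $\J$. Now (i) follows from (S3) and (S1).

It also follows that $T$ is a line bundle on a divisor of $S$, so that (\ref{ideal}) applies. For any infinitesimal family in $\Gamma$ the polynomial $f'$ annihilates $T$, and hence vanishes on the family of divisors $D\subset S$ given by $\phi=v=0$. But on $S$ it is a section of $\pi^*K^n$, of degree $2p-2<N$. So $f'=f$ in the family, and $\psi=0$. Therefore $\Gamma$ is, scheme-theoretically, the space of inclusions
$$L\subset L(kD),\qquad D\in S^{(N)},$$
where $L$ (for $\Av$) or $L(kD)$ (for $\Av'$) lies in the intersection of $\J$ with the support of $\spe F$.

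In cases (ii) and (iii) we conclude that $\Gamma$ is smooth, that near $\Gamma$ the spectral sheaf is a vector bundle $\mathcal F$ on the smooth Lagrangian $\Xi$, and that $\rho:\Gamma\to Y\times_{\Bun}\J$ is smooth and proper. In (ii) a fibre of $\rho$ consists of $sk^{2p}$ projective spaces of dimension $c=e$. In (iii) it is $S^{(N)}$, of dimension $c=N$.

\noindent 2. Since the intersection is smooth, $\Tor_i(\OO_\Xi,\OO_C)$ is the $i$th exterior power of the intersection of the two conormal bundles. The symplectic form identifies this intersection with $T\Xi\cap TC^\perp$, the tangent bundle along the fibres of $\rho$. So the complex whose direct image appears in (S3) has cohomology sheaf $\mathcal G\otimes\Omega^i_\rho$ in degree $i-c$, where
$$\mathcal G=\mathcal F\vert_\Gamma\otimes\omega_{Q/Y}\,\omega_\rho^{-1}.$$
Take determinants in the exact sequence
$$0\to T\Gamma\to T\Xi\to\Omega^1_{Q/Y}\to\Omega^1_\rho\to0.$$
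On a fibre of $\rho$ this gives $K_QK_\Xi^{-1}\cong(\omega_{Q/Y}\,\omega_\rho^{-1})^2$. By Proposition \ref{half}, $\mathcal G$ has a holomorphic connection on each fibre.

\noindent 3. In case (ii), $\mathcal G$ is a line bundle and is therefore trivial on each projective space. The cohomology of $\Omega^i$ is one-dimensional and lies in degree $i$. So the spectral sequence has just one term in each of the degrees $-e,-e+2,\dots,e$, and this is a vector bundle of rank $sk^{2p}$ on $\J$. The lowest is $\rho_*\mathcal G$. When $s=1$ it has the stated form, because $\ell^{-1}\mathcal G$ descends from $S^{(N)}$ to $\Pic^N(S)$.

\noindent 4. In case (iii) there is nothing below degree $-N$. In that degree we have $\rho_*\mathcal G$, which is a vector bundle on $\J$ by (S1), and we must show that it is non-zero. Some perverse cohomology of $\Av'F$ is non-zero, and by (S1) its spectral sheaf is supported on the whole of $\J$. So on a general fibre $S^{(N)}$, some $\mathcal G\otimes\Omega^i$ has non-zero cohomology.

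A bundle with a holomorphic connection on $S^{(N)}$ is trivial on the projective spaces, and descends with its connection to $\Pic^N(S)$. By \cite{Mat} it is then a direct sum of bundles $P\otimes\mathcal U$, where $P$ is a degree zero line bundle and $\mathcal U$ is an iterated extension of trivial bundles. The direct images of $\Omega^i$ on $\Pic^N(S)$ are also such extensions, so a summand with $P$ non-trivial contributes no cohomology. Hence some $P$ is trivial, and $\mathcal G$ has a section on the general fibre.
\end{prf}

The object we are interested in is
$$H_E=\pH^{-e}\Av\Fc.$$
It has rank $k^{2p}$ on $S$, so by Proposition \ref{divide} it has at most $k^p$ simple summands. Comparison with $\delta_V$ shows that the bound is attained.

\begin{prp}\label{mult}
$H_E$ is the direct sum of $k^p$ copies of one simple perverse sheaf, whose support is the whole of $\mathcal B_d$.
\end{prp}
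\begin{prf}
Let $F$ be a simple summand. Then $\spe F$ is a non-zero direct summand of $\spe H_E$, so $F$ has positive rank $r_F$ on $S$ and in particular has full support. There is a non-zero map $F[e]\to\Av\Fc$, so by adjunction $\Av'F\ne0$. By Proposition \ref{av}(iii), $F'=\pH^{-N}\Av'F$ has positive rank $r_{F'}$ on $S$. By Proposition \ref{divide} both $r_F$ and $r_{F'}$ are at least $k^p$.

Choose $V$ as in Proposition \ref{delta}, and such that for every $F$ the perverse cohomology sheaves of $\Av'F$ are local systems near $V$. By (S1) the local system $F'$ has rank $mr_{F'}$. Proposition \ref{av}(i) gives $\Av\delta_V\cong\Av IC_V$. By (ii) its top perverse cohomology $H_V$ is in degree $e$ and has rank $mk^{2p}$ on $S$. So
$$\Hom(H_V,F)=\Hom(\Av\delta_V,F[-e])=\Hom(\delta_V,\Av'F[p-N]).$$
The lowest term of $\Av'F[p-N]$ is $F'[p]$, and $V$ has codimension $p$. The right hand side is therefore the fibre of the local system $F'$ at $V$. Hence $F$ occurs $mr_{F'}$ times in the semisimple sheaf $H_V$. Summing over the isomorphism classes of $F$ and comparing ranks on $S$,
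$$mk^{2p}\ge\sum_F m\,r_{F'}r_F.$$
Each term is at least $mk^{2p}$. So there is only one, and $r_F=k^p$.
\end{prf}

\section{The connection}
The definition of $H_E$ makes sense for every $E\in\M$. To see how it varies we express it in terms of harmonic forms on a fixed variety.

Take a chart $Y$ which is a principal bundle, with connected structure group, over a dense open substack of $\mathcal B_d$. For example we may add a basis of $\ell$ and a basis of sections of a large twist of the bundle. Simple sheaves with full support then remain simple on any dense open subset of $Y$. The sheaf
$$F_E=a^*\Fc\otimes b^*\LL_E[nd]$$
on $Q$ is the intersection complex of a local system $\sigma'\otimes E^{(N)}$ on a smooth locally closed subvariety $R$, on which the divisor $D$ on $\Sigma$ is reduced. Here $\sigma'$ has rank one and finite order, and neither $R$ nor $\sigma'$ depends on $E$.

Let $R'\to R$ be the Galois covering which trivializes $\sigma'$ and orders the points of $D$. Choose a smooth equivariant partial compactification $X$ of $R'$ with a projective map $r:X\to Q\times\Sigma^N$. Its image is finite over $Q$. By the decomposition theorem for Hodge modules \cite{Sai}, the intersection complex of the generic part of $r_*\Q$ is a direct summand of $Rr_*\Q$. Averaging the inclusion and the projection, we may assume that the idempotent commutes with the Galois group. Let $\epsilon$ be its product with the idempotent of the character which defines $\sigma'$, and write $E_X$ for the pull-back of $E^{\boxtimes N}$. Then $F_E$ is the image of $\epsilon$ on the direct image of $E_X[\dim X]$.

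Let $U\subset Y$ be a dense open set over which $X$ is smooth, fix $y\in U$, and put $j=\dim X_y-e$. For every $E$, the sheaf $H_E$ is a local system on $U$ with fibre
$$\bH_E=\epsilon H^j(X_y,E_X).$$
We define $\bA_E\subset\End\bH_E$ to be the commutant of the monodromy action of $\pi_1(U,y)$. If $E\in\Mr$, then $\bH_E$ has dimension $mk^{2p}$ and, by Proposition \ref{mult}, $\bA_E$ is an algebra of $k^p\times k^p$ matrices.

Now $E_X$ is a harmonic bundle on the smooth projective variety $X_y$. By the K\"ahler identities \cite{Sim}, the operators $D_\lambda$ on $X_y$ all have the same harmonic forms, and this identifies their cohomology groups. The operator $\epsilon$ respects the identification, for the following reason. An endomorphism of the direct image of $\Q$ from $X_y$ is a homology class of degree $2\dim X_y$ on the projective variety $X_y\times_{Q\times\Sigma^N}X_y$, acting as a correspondence \cite[\S8.6]{CG}. Ours is a Hodge class, so it comes from a Hodge class on a resolution of this variety. It therefore acts by pulling back a form, multiplying by a fixed closed form, and pushing forward. This map from forms to currents preserves type and commutes with every $D_\lambda$, and the same is true of the Galois group.

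Let $Z$ be the set where $\dim\bH_E$ or $\dim\bA_E$ differs from its value on $\Mr$, and put $\M^\circ=\M\setminus Z$. The first dimension is upper semicontinuous on the character variety, and so is the second where the first is minimal. Thus $Z$ is a closed complex subvariety for $J$, disjoint from $\Mr$. If we multiply $\Phi$ by a complex number of modulus one, the harmonic bundle $H_E$ on $U$ changes only by the same factor in its Higgs field. By (S1) its endomorphisms are unchanged. So $\bA_E$ is also the commutant of the monodromy for $D_\lambda$ whenever $\vert\lambda\vert=1$, and $Z$ is a subvariety for $I_i$ as well. Its tangent spaces at general points are therefore quaternionic, and it has real codimension at least four.

\begin{prp}\label{conn}
Locally on $\M^\circ$, after a choice of universal bundle, the spaces $\bH_E$ form a vector bundle $\bH$ with a hyperholomorphic connection. Its $(0,1)$-part for $I_\lambda$ is the natural holomorphic structure on the cohomology of $D_\lambda$.
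\end{prp}
\begin{prf}
The first part of the argument is the one used for the Dirac operator in \cite{Hit2}. The hyperk\"ahler quotient gives a local universal bundle a connection $\nabla$ in the directions of $\M$, whose curvature has type $(1,1)$ for each $I_\lambda$ (see also \cite{HH}). Since $D_\lambda$ is holomorphic in $(A,\Phi)$, it commutes with $\nabla_v$ whenever $v$ has type $(0,1)$ for $I_\lambda$. Both properties pass to the bundle of forms on $X_y$ with values in $E_X$.

Let $\M'\subset\M^\circ$ be the open set where the dimension of the whole of $H^j(X_y,E_X)$ is minimal. Here the harmonic forms are a smooth subbundle, and orthogonal projection of $\nabla$ gives a unitary connection. If $s$ is a smooth family of $D_\lambda$-closed forms and $v$ has type $(0,1)$, then $\nabla_vs$ is closed and represents $\bar\partial_v[s]$. So the connection induces the holomorphic structure for every $\lambda$, and is hyperholomorphic. The idempotent $\epsilon$ is holomorphic for both $J$ and $-J$, hence parallel. This proves the statement on $\M'$.

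Now let $E_0$ be any point of $\M^\circ$. For $E$ near $E_0$, the eigenspaces of the Laplacian with small eigenvalues form a smooth finite-dimensional subcomplex which computes the cohomology of each $D_\lambda$. Follow $\epsilon$ by the projection onto this subcomplex. We obtain an endomorphism of it which commutes with every $D_\lambda$ and is idempotent at $E_0$. Its generalized eigenspaces with eigenvalue near $1$ form a smooth subcomplex $\mathcal E^*$ with cohomology $\epsilon H^*$. There is a smooth projection $\Pi$ from forms onto $\mathcal E^*$, which is a chain map and induces $\epsilon$.

The differentials of $\mathcal E^*$ vanish at $E_0$, and the cohomology in degree $j$ has constant dimension. So the differentials into and out of $\mathcal E^j$ vanish identically, and $\mathcal E^j\cong\bH$. Then $\Pi\nabla$ is a smooth connection near $E_0$. On $\M'$ it agrees with the previous one, because it has the same $(0,1)$-parts for $J$ and $-J$. By continuity it has the stated $(0,1)$-parts and curvature everywhere. It is unitary because every loop can be approximated by loops in $\M'$.
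\end{prf}

\begin{thm}\label{main}
Let $n,k\ge2$. There is a closed subset $Z\subset\M\setminus\Mr$ of real codimension at least four, and on its complement a bundle $\bA$ of matrix algebras with a hyperholomorphic $PU(k^p)$-connection, such that on every smooth fibre
$$\bA\cong\End W_S$$
as holomorphic bundles of algebras. Here $W_S$ is the Fourier-Mukai transform of the $k$th power of the theta bundle. Over $\Mr$, $\bA$ is the Fourier-Mukai transform of a line bundle of order dividing $k$ on the multisection $\M[k]$.
\end{thm}
\begin{prf}
Two local universal bundles differ by a line bundle, so $\End\bH$ is a hyperholomorphic bundle of algebras on the whole of $\M^\circ$. The monodromy operators depend holomorphically on the local system and their commutant has constant dimension. So $\bA$ is a holomorphic subbundle for $J$. We saw that it is also the commutant at $\lambda=-1$, so it is holomorphic for $-J$. It is therefore parallel. Since $\M^\circ$ is connected every fibre is a matrix algebra. The holonomy is a relatively compact group of automorphisms, and so lies in a conjugate of $PU(k^p)$.

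It remains to identify $\bA$ on the fibre $\{E_\eta:\eta\in\Jac(S)\}$. When $\spe F_E$ is computed by (S2) and (S3) as a direct image from $Q\times\Sigma^N$, $E$ enters only through the tensor product with the Higgs bundle $E^{\boxtimes N}$. Functions on $S^{(N)}$ act on this by means of the Higgs fields on the $N$ factors, commuting with the differentials and with $\epsilon$. Passing from $E_0$ to $E_\eta$ has the effect of tensoring, over these functions, with the symmetric power $\eta^{(N)}$. Near $\Gamma$ the sheaf $\spe F_E$ is a line bundle on $\Xi$, so the functions act through a map $\Xi\to S^{(N)}$. At a general point, where $E^{\boxtimes N}$ splits into eigenspaces, this map is the divisor $D$ given by $\phi=v=0$ in (\ref{ideal}), and hence it is so everywhere.

Thus $\mathcal G$ is replaced by $\mathcal G\otimes\eta^{(N)}$. Now $\eta^{(N)}$ is the pull-back of $P_\eta$ from $\Pic^N(S)$, so Proposition \ref{av}(ii) gives
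$$\spe H_{E_\eta}\cong\ell\otimes[k]_*(GP_\eta),$$
holomorphically in $\eta$. By Proposition \ref{divide}, $c_1(G)=[k]^*(\Theta/k+\kappa)=k\Theta+[k]^*\kappa$. A line bundle pulled back by $[k]$ does not affect the endomorphisms of the direct image, so we may suppose that $c_1(G)=k\Theta$. Since $[k]$ is a Galois covering with group $\Jac(S)[k]$, the endomorphism algebra of $\spe H_{E_\eta}$ is then exactly (\ref{theta}).

This algebra acts on the fibre at $y$ of the Higgs bundle $\spe H_{E_\eta}$, which is $\bH$ with its holomorphic structure for $I$. We obtain a holomorphic map of algebras $\End W_S\to\End\bH$. Its image contains $\bA$ because $\spe$ is a functor, and both have rank $k^{2p}$. So it is an isomorphism onto $\bA$.

By Section \ref{higgs}, $\bA$ is on $\Mr$ the transform of a line bundle $\mathcal T$ on $\M[k]$. Along the canonical section the non-zero elements of $\mathcal T_a$ are invertible and their $k$th powers are scalars, which trivializes $\mathcal T^k$.
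\end{prf}

Locally $\bA=\End\bW$, where $\bW$ is a vector bundle with a hyperholomorphic $SU(k^p)$-connection. Globally $\bW$ is twisted by a flat gerbe. On each smooth fibre it agrees projectively with the transform of the $k$th power of the determinant line bundle, as Gukov's prediction requires.

\begin{rmk}
Projectively hyperholomorphic bundles with this kind of restriction to Lagrangian fibres are known on certain compact hyperk\"ahler manifolds, see for example \cite{OG},\cite{HS}. There the connection comes from stability, by the theorems of Uhlenbeck-Yau and Verbitsky, an argument which depends on compactness.
\end{rmk}

To pass to $SL(n)$ we need two symmetries of $\bA$. Let $\M_1$ be the group of rank one Higgs bundles of degree zero on $\Sigma$.

\begin{prp}\label{norm}
There is a parallel grading $\bA=\bigoplus\bA_w$ by $w\in\Jac(\Sigma)[k]$, in which $P_a$ has degree $\Nm(a)$. The action $E\mapsto E\otimes\gamma^k$ of $\gamma\in\M_1$ lifts to a holomorphic action on $\bA$ which preserves the product and the connection. If $\gamma^k$ is trivial then $\gamma$ acts trivially on $\bA_0$.
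\end{prp}
\begin{prf}
On $X$ we have $\OO(kD)\cong\det V'\otimes\det V_0^{-1}$, where $D$ is the divisor on $\Sigma$. So the map from $X_y$ to $\Pic^N(\Sigma)$ takes its values in a coset of $\Jac(\Sigma)[k]$. This divides $X_y$ into open and closed pieces and gives a parallel decomposition of $\bH$, hence a grading of $\End\bH$. The monodromy permutes the pieces by translations, so $\bA$ is a graded subalgebra. On a smooth fibre, the part of $[k]_*(GP_\eta)$ which comes from $\xi\in\Pic^N(S)$ belongs to the piece $\Nm(\xi)$, and the summands of (\ref{theta}) act by translating $\xi$. With the appropriate sign convention for the grading, $P_a$ therefore has degree $\Nm(a)$.

Next, $\gamma^{\boxtimes N}$ is pulled back from a rank one harmonic bundle on $\Pic^N(\Sigma)$, and the $k$th power of this is pulled back from $\Pic^{d}(\Sigma)$. So $(\gamma^k)_X$ is pulled back from $U$, by an isomorphism which is holomorphic in $\gamma$ and canonical up to one overall scalar. It follows that $H_{E\otimes\gamma^k}$ is the tensor product of $H_E$ with a rank one harmonic bundle on $U$, and this gives the action. If $\gamma^k$ is trivial the isomorphism is a scalar on each piece of $X_y$, and so commutes with $\bA_0$.
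\end{prf}

\section{Mirror symmetry for $SL(n,\R)$}
Now take $k=2$. The intersection of the $GL(n,\R)$-character variety with $\Mr$ is $\M[2]$. A point $a\in\Jac(S)[2]$ defines a theta characteristic $a\otimes\pi^*K^{n/2}$ on $S$. Write $\varphi_S(a)$ for its parity, and $\varphi_\Sigma(w)$ for that of $w\otimes K^{1/2}$ on $\Sigma$. By Theorem 1 of \cite{Hit}, the Stiefel-Whitney classes of the real bundle corresponding to $a$ are
\begin{equation}
w_1=\Nm(a),\qquad w_2=\varphi_S(a)+\varphi_\Sigma(w_1).
\label{sw}
\end{equation}
For $SL(n,\R)$ the trace of $\Phi$ vanishes and $w_1=0$, so that $a$ lies in the Prym variety. The mirror should then live on the moduli space for the Langlands dual group $PGL(n,\C)$, by which we mean the orbifold quotient of the $SL(n,\C)$-moduli space by $\Jac(\Sigma)[n]$.

\begin{thm}\label{real}
Let $n\ge3$. There is a hyperholomorphic vector bundle $\bV$ on $\M\setminus Z$, locally isomorphic to $\bW\otimes\bW$, with a parallel decomposition
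$$\bV=\bigoplus\bV_{w_1,w_2},\qquad w_i\in H^i(\Sigma,\Z_2),$$
which has the following properties.

\noindent {\rm (i)} Over $\Mr$, $\bV_{w_1,w_2}$ is the Fourier-Mukai transform of a line bundle of finite order on the part of the $GL(n,\R)$-character variety with Stiefel-Whitney classes $w_1,w_2$.

\noindent {\rm (ii)} $\bV_{w_1,w_2}$ lies in $\Sym^2\bW$ if $w_2=\varphi_\Sigma(w_1)$, and in $\Lambda^2\bW$ otherwise.

\noindent {\rm (iii)} $\bV_{0,0}\subset\Sym^2\bW$ and $\bV_{0,1}\subset\Lambda^2\bW$ define hyperholomorphic bundles on the $PGL(n,\C)$-moduli space, outside the image of $Z$. On each smooth fibre they are the Fourier-Mukai transforms of the points of the $SL(n,\R)$-character variety with $w_2=0$ and $w_2=1$ respectively.
\end{thm}
\begin{prf}
\noindent 1. We work first over $\Mr$. The function $\varphi(a)=\varphi_S(a)+\varphi_S(0)$ is locally constant on $\M[2]$, and on each fibre it is a quadratic form whose bilinear form is the intersection pairing $(a,b)$ \cite{At2}. Let $\tau$ act on the summand $P_a$ of $\bA$ by $(-1)^{\varphi(a)}$. Since $P_a$ and $P_b$ commute up to the sign $(-1)^{(a,b)}$, $\tau$ is a holomorphic anti-involution.

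Locally $\tau$ is therefore the transpose with respect to a non-degenerate holomorphic bilinear form $\beta$ on $\bW$, which is either symmetric or skew. Normalize it by $\det\beta=1$. It is then unique up to a root of unity, and gives an isomorphism
$$\bA=\bW\otimes\bW^*\cong\bW\otimes\bW$$
with the same ambiguity. So the tensor product connection defines a second hyperholomorphic connection $\nabla'$ on $\bA$, over the whole of $\Mr$, with the same holomorphic structure for $I$.

The two eigenbundles of $\tau$ correspond to $\Sym^2\bW$ and $\Lambda^2\bW$, and are parallel for $\nabla'$. They are the sums of the $P_a$ over the even and the odd theta characteristics, and Riemann's count shows that the even ones give $\Sym^2\bW$. Now $\nabla'$ is determined by the product, the original connection and $\tau$, so it is preserved by any symmetry which preserves these. The characters of $\Jac(\Sigma)[2]$, acting through the grading of Proposition \ref{norm}, are such symmetries. So each $\bA_w$ is parallel for $\nabla'$. By (\ref{sw}), intersecting $\bA_{w_1}$ with the eigenbundles of $\tau$ gives a parallel decomposition according to $w_1$ and $w_2$.

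\noindent 2. Next we extend across the discriminant. Take a small ball in $\M^\circ$ on which $\bW$ is defined. On its intersection with $\Mr$ the choices of $\beta$ define a flat line bundle $\mathcal N$ of finite order, and $(\bA,\nabla')\cong\bW\otimes\bW\otimes\mathcal N$. The monodromy of $\mathcal N$ around an irreducible divisor in $\M\setminus\Mr$ is a root of unity which is constant along the divisor.

The spectral curves which split into components of degrees $n_1$ and $n_2$ have codimension $2n_1n_2(g-1)-1\ge3$ in $B$. The map $h$ is flat \cite{Lau2}, and its fibre over an integral curve is the compactified Jacobian, which is integral \cite{BNR},\cite{AIK}. So each of our divisors is the reduced zero set of $\Delta\circ h$, where $\Delta$ is an irreducible polynomial on $B$. Tensor $(\bA,\nabla')$ with the flat line bundle defined by a product of suitable rational powers of these polynomials, so as to cancel all the monodromies.

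The fundamental group of the intersection of the ball with $\Mr$ is generated by loops around the divisors, so $\mathcal N$ has now become trivial. The bundle therefore extends over each ball as $\bW\otimes\bW$, with its connection, and this defines $\bV$. Parallel subbundles extend too, since every loop can be approximated by loops in $\Mr$. The line bundle we used comes from the base, so it only changes $\mathcal T$ by a line bundle of finite order. This proves (i) and (ii).

\noindent 3. The group $\M_1$ acts on $\Mr$ by translating spectral curves by one-forms and translating along the fibres. Its action on $\bA$ in Proposition \ref{norm} preserves each summand $P_a$, since these are pairwise non-isomorphic and invariant under translation. It therefore preserves $\tau$ and $\nabla'$. It also fixes the polynomials $\Delta$, so it acts on $\bV$. Elements of order two act trivially on $\bV_{0,w_2}$, so on this bundle we have a lift of the usual action $E\mapsto E\otimes\gamma$.

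Restrict to the $SL(n,\C)$-moduli space, which is a hyperk\"ahler submanifold, and divide by $\Jac(\Sigma)[n]$. A smooth fibre of the quotient is $\Jac(S)/\pi^*\Jac(\Sigma)$, the dual of the Prym variety. A line bundle has at most one holomorphic linearization for the action of an abelian variety. So for $a$ in the Prym variety, $P_a$ descends to the line bundle which $a$ defines on the dual. This proves (iii).
\end{prf}

\begin{rmks}

\noindent 1. The rank of $\bV_{0,0}$ is the number which Hitchin computed from the Arf invariant in Proposition 2 of \cite{Hit}. His mod $2$ index appears on the mirror side as the distinction between symmetric and skew tensors.

\noindent 2. For $n=2$ we have $SL(2,\R)\cong SU(1,1)$, and the even exterior powers in \cite{Hit} make up the even Clifford algebra of the Dirac bundle. In higher rank $\bW$ thus takes the place of the spinor bundle. We have not compared the two connections for $n=2$.

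\noindent 3. As in \cite{Hit}, the mirror is recognized by its restriction to the smooth fibres. We have not identified the line bundle of finite order in (i). The natural guess, in view of Proposition \ref{half}, is a square root of the canonical bundle of the real character variety.

\noindent 4. For $k=1$ the construction of \cite{FGV} works for every irreducible local system, and this leads us to expect that $Z$ is empty. Our argument uses the smoothness of the spectral curve and does not prove it.
\end{rmks}

\begin{thebibliography}{99}
\bibitem{AIK} A.Altman, A.Iarrobino \& S.Kleiman, Irreducibility of the compactified Jacobian, in ``Real and complex singularities (Oslo 1976)'', Sijthoff and Noordhoff (1977), 1--12.
\bibitem{At1} M.F.Atiyah, Complex analytic connections in fibre bundles, {\it Trans. Amer. Math. Soc.} {\bf 85} (1957), 181--207.
\bibitem{At2} M.F.Atiyah, Riemann surfaces and spin structures, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 4} (1971), 47--62.
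\bibitem{BS} D.Baraglia \& L.P.Schaposnik, Real structures on moduli spaces of Higgs bundles, {\it Adv. Theor. Math. Phys.} {\bf 20} (2016), 525--551.
\bibitem{BGKP} V.Baranovsky, V.Ginzburg, D.Kaledin \& J.Pecharich, Quantization of line bundles on Lagrangian subvarieties, {\it Selecta Math.} {\bf 22} (2016), 1--25.
\bibitem{BNR} A.Beauville, M.S.Narasimhan \& S.Ramanan, Spectral curves and the generalised theta divisor, {\it J. Reine Angew. Math.} {\bf 398} (1989), 169--179.
\bibitem{BZSV} D.Ben-Zvi, Y.Sakellaridis \& A.Venkatesh, Relative Langlands duality, arXiv 2409.04677.
\bibitem{CG} N.Chriss \& V.Ginzburg, ``Representation theory and complex geometry'', Birkh\"auser, Boston (1997).
\bibitem{DP} R.Donagi \& T.Pantev, Geometric Langlands and non-abelian Hodge theory, {\it Surveys in Differential Geometry} {\bf 13} (2009), 85--116.
\bibitem{FGV} E.Frenkel, D.Gaitsgory \& K.Vilonen, On the geometric Langlands conjecture, {\it J. Amer. Math. Soc.} {\bf 15} (2002), 367--417; completed by D.Gaitsgory, On a vanishing conjecture appearing in the geometric Langlands correspondence, {\it Ann. of Math.} {\bf 160} (2004), 617--682.
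\bibitem{Gin} V.Ginzburg, Characteristic varieties and vanishing cycles, {\it Invent. Math.} {\bf 84} (1986), 327--402.
\bibitem{Guk} S.Gukov, Quantization via mirror symmetry, {\it Japan. J. Math.} {\bf 6} (2011), 65--119.
\bibitem{HLM} T.Hameister, Z.Luo \& B.Morrissey, Relative Dolbeault geometric Langlands via the regular quotient, arXiv 2409.15691.
\bibitem{HS} M.Hartlieb \& S.Shah, Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations, arXiv 2608.13403.
\bibitem{HH} T.Hausel \& N.J.Hitchin, Very stable Higgs bundles, equivariant multiplicity and mirror symmetry, {\it Invent. Math.} {\bf 228} (2022), 893--989.
\bibitem{HMP} T.Hausel, A.Mellit \& D.Pei, Mirror symmetry with branes by equivariant Verlinde formulae, arXiv 1712.04408.
\bibitem{Hit1} N.J.Hitchin, The self-duality equations on a Riemann surface, {\it Proc. London Math. Soc.} {\bf 55} (1987), 59--126.
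\bibitem{Hit2} N.J.Hitchin, The Dirac operator, in ``Invitations to Geometry and Topology'', Oxford University Press, Oxford (2002), 208--232.
\bibitem{Hit} N.J.Hitchin, Higgs bundles and characteristic classes, in ``Arbeitstagung Bonn 2013'', Progr. Math. {\bf 319}, Birkh\"auser (2016), 247--264.
\bibitem{Jac} H.Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, {\it C. R. Acad. Sci. Paris} {\bf 312} (1991), 957--961.
\bibitem{KW} A.Kapustin \& E.Witten, Electric-magnetic duality and the geometric Langlands program, {\it Commun. Number Theory Phys.} {\bf 1} (2007), 1--236.
\bibitem{KS} M.Kashiwara \& P.Schapira, ``Sheaves on manifolds'', Springer-Verlag, Berlin (1990).
\bibitem{Lau1} G.Laumon, Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions, {\it Duke Math. J.} {\bf 54} (1987), 309--359.
\bibitem{Lau2} G.Laumon, Un analogue global du c\^one nilpotent, {\it Duke Math. J.} {\bf 57} (1988), 647--671.
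\bibitem{Lus} G.Lusztig, Fourier transforms on a semisimple Lie algebra over $\mathbf F_q$, in ``Algebraic groups, Utrecht 1986'', Lecture Notes in Math. {\bf 1271}, Springer (1987), 177--188.
\bibitem{Lys1} S.Lysenko, Twisted geometric Langlands correspondence for a torus, arXiv 1312.4310.
\bibitem{Lys2} S.Lysenko, Geometric Whittaker models and Eisenstein series for $Mp_2$, arXiv 1211.1596.
\bibitem{Mat} Y.Matsushima, Fibr\'es holomorphes sur un tore complexe, {\it Nagoya Math. J.} {\bf 14} (1959), 1--24.
\bibitem{Mir} I.Mirkovi\'c, Character sheaves on reductive Lie algebras, {\it Moscow Math. J.} {\bf 4} (2004), 897--910.
\bibitem{Mo1} T.Mochizuki, ``Wild harmonic bundles and wild pure twistor $D$-modules'', Ast\'erisque {\bf 340} (2011).
\bibitem{Mo2} T.Mochizuki, ``Mixed twistor $D$-modules'', Lecture Notes in Math. {\bf 2125}, Springer (2015).
\bibitem{Mum} D.Mumford, On the equations defining abelian varieties I, {\it Invent. Math.} {\bf 1} (1966), 287--354.
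\bibitem{OG} K.G.O'Grady, Modular sheaves on hyperk\"ahler varieties, {\it Algebr. Geom.} {\bf 9} (2022), 1--38.
\bibitem{Sab} C.Sabbah, ``Polarizable twistor $\mathcal D$-modules'', Ast\'erisque {\bf 300} (2005).
\bibitem{Sai} M.Saito, Mixed Hodge modules, {\it Publ. Res. Inst. Math. Sci.} {\bf 26} (1990), 221--333.
\bibitem{Sim} C.Simpson, Higgs bundles and local systems, {\it Inst. Hautes \'Etudes Sci. Publ. Math.} {\bf 75} (1992), 5--95.
\end{thebibliography}
\end{document}
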